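\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Tot}{\mathrm{Tot}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Realizing measure preserving group actions on manifolds: universal spheres and an obstruction for Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An action of a group $G$ on a compact space is ``fully universal'' if every free Borel $G$-system embeds in it so that all invariant probability measures acquire full support. We construct a fully universal action on a sphere for every infinite countable group of finite virtual cohomological dimension and for every non-compact Lie group with finitely many components. Hence every free probability preserving action of such a group is isomorphic to an action by volume preserving homeomorphisms of a sphere. This answers a question of Chandgotia and Meyerovitch. In the other direction, we find a measure theoretic obstruction to realization by homeomorphisms. The least dimension of a sphere that carries a Bernoulli shift of a product of $k$ non-abelian free groups lies between $k$ and $6k+5$, and the Bernoulli shifts of $\SO_3(\Q)$ have no model on any manifold.
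\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper concerns a topological form of von Neumann's realization problem: which measure preserving actions of a group are isomorphic to actions by volume preserving homeomorphisms of a compact manifold? Chandgotia and Meyerovitch \cite{CM} proved that every free action of $\Z$ is, and asked what happens for $\Z^2$, for free groups, for flows and for more general groups. We give a positive answer for a large class of groups, with no amenability or entropy assumption. We also show that outside this class the answer can be negative, even for a group that acts essentially freely and ergodically on $S^2$ by rotations.

A \emph{Borel $G$-system} is a Borel action of $G$ on a standard Borel space, and an \emph{embedding} is an equivariant Borel injection. Call a continuous action of $G$ on a compact metric space \emph{fully universal} if every free Borel $G$-system has an embedding in it that sends each invariant probability measure to a measure of full support. No null set is discarded in this definition.

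We call $G$ \emph{admissible} if it is a non-compact second countable Lie group, possibly discrete, that has a smooth, proper and effective action on some Euclidean space. Infinite countable groups of finite virtual cohomological dimension are admissible, and so are the non-compact closed subgroups of Lie groups with finitely many components (Lemma \ref{lem:examples}). Our first main result is:

\begin{thm}\label{thm:universal}
An admissible group $G$ has a fully universal action on the sphere $S^d$ for every sufficiently large $d$. If $G$ is discrete and acts freely and properly on $\R^n$, then any $d\ge 3n+5$ will do.
\end{thm}

The second main result shows that the dimension must depend on the group. Manifolds are topological, Hausdorff and second countable. They may be non-compact and may have boundary.

\begin{thm}\label{thm:obstruction}
For every $k\ge1$ there is $r(k)$ with the following property. Let $\Gamma$ be a countable group that satisfies one of these conditions:
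\begin{enumerate}[(a)]
\item $\Gamma$ contains $k$ pairwise commuting non-amenable subgroups.
\item A subgroup of $\Gamma$ acts on $k$ regular trees of finite degrees at least $r(k)$, and the diagonal action on the vertices of their product is free and has finitely many orbits.
\end{enumerate}
Let $\Gamma$ act by homeomorphisms on a manifold $M$ of dimension $d$. If $2d<k$, or if $M=S^d$ and $d<k$, then every equivariant measurable map from a Bernoulli shift of $\Gamma$ to $M$ is almost everywhere constant.
\end{thm}

A \emph{model} of a probability preserving action is an isomorphic copy given by an invariant measure of a continuous action. Theorem \ref{thm:obstruction} excludes models of all non-trivial factors of Bernoulli shifts, whatever the support of the measure.

\subsection{A short survey of earlier work}
Lind and Thouvenot \cite{LT} realized every free ergodic $\Z$-action of finite entropy by a homeomorphism of $\mathbb T^2$ that preserves Lebesgue measure. They first found a fully supported model and then applied the theorem of Oxtoby and Ulam \cite{OU} on homeomorphic measures. Quas and Soo \cite{QS}, Burguet \cite{Bur}, and Chandgotia and Meyerovitch \cite{CM} developed this into a theory of universal systems based on specification, and \cite{CM} removed the entropy assumption from the Lind--Thouvenot theorem. These proofs code along Rokhlin towers, which are not available for non-amenable groups. On the Cantor set, Elek \cite{Elek} constructed for every countably infinite group a free action that embeds all free Borel actions. We know of no published theorem that realizes all free actions of a non-amenable group on a compact manifold.

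The differentiable problem has a different answer. A recent preprint \cite{OAI} gives an ergodic transformation of zero entropy with no $C^\infty$ volume preserving model. For lattices in semisimple linear groups whose non-compact simple factors have rank at least two, Rodriguez Hertz and Wang \cite{RHW} proved that real-analytic actions on closed manifolds preserving an ergodic volume are measurably isomorphic to affine actions on finite unions of double coset spaces. Fisher and Silberman \cite{FS} found torsion-free groups with no non-trivial smooth volume preserving actions.

For homeomorphisms, the classical obstruction comes from torsion: $(\Z/p)^\infty$ cannot act effectively on a compact connected manifold \cite{MS}. This excludes all free actions of a group at once. Theorem \ref{thm:obstruction} distinguishes between free ergodic actions of the same group.

\subsection{Some consequences}
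\begin{cor}\label{cor:volume}
Let $G$ and $d$ be as in Theorem \ref{thm:universal}. Every essentially free action of $G$ on a standard probability space that preserves the measure is isomorphic to a continuous volume preserving action on $S^d$. These actions on $S^d$ can all be taken in one topological conjugacy class. For countable free groups one can take $d=5$.
\end{cor}

This covers $\Z^k$, $\R^k$, $\SL_n(\R)$, $\SL_n(\Z)$, all infinite lattices in connected Lie groups, torsion-free hyperbolic groups and infinite mapping class groups of closed surfaces. In particular, no measurable classification like that of \cite{RHW} holds for homeomorphisms.

Together the two theorems determine the order of magnitude of the dimension in a basic case. We write $F_2$ for the free group of rank two.

\begin{cor}\label{cor:products}
A non-trivial Bernoulli shift of $F_2^k$ has a volume preserving model on $S^{6k+5}$. It has no model on $S^d$ for $d<k$, and none on any manifold of dimension less than $k/2$. Non-trivial Bernoulli shifts of the finitely generated left-orderable group $F_2\wr\Z$ have no model on any manifold.
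\end{cor}

\begin{cor}\label{cor:rotations}
Let $R$ be a subring of $\Q$ in which some odd prime is invertible. If only finitely many primes are invertible in $R$, then every essentially free probability preserving action of $\SO_3(R)$ has a volume preserving model on a sphere. Otherwise, no non-trivial factor of a Bernoulli shift of $\SO_3(R)$ has a model on a manifold.
\end{cor}

\subsection{Main ideas and outline of the proofs}
The proof of Theorem \ref{thm:universal} has three steps. First, all free Borel $G$-systems embed in one compact finite dimensional $G$-space $K$ of labelled nets. For discrete groups this step is close to \cite{Elek}. Second, we place $K$ in a sphere. Since $G$ acts properly on $\R^n$, it acts properly on $K\times\R^n$, and this action is easily embedded in one on a Euclidean space. We straighten the leaves $\{k\}\times\R^n$ by Klee's trick \cite{Klee}, and then remove the $\R^n$ coordinate by an explicit collapse that is equivariant in the limit.

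Third, we spread the measures over the whole sphere by successive conjugations, in the manner of Anosov and Katok \cite{AK}. Each conjugacy almost commutes with the action and moves a rare marked part of $K$ into a prescribed open set. It is turned off slowly along the orbits, so its error is uniformly small. This is why no F{\o}lner sets are needed.

Theorem \ref{thm:obstruction} is a measurable version of van Kampen's embedding obstruction, which Bestvina, Kapovich and Kleiner \cite{BKK} adapted to proper actions. Two independent samples of a Bernoulli shift give two distinct points of $M$. By exchanging the samples at a varying set of sites we obtain a family of such pairs, indexed by a sphere of any dimension, in which antipodal parameters give the same pair in opposite orders. If the pair depended continuously on the parameter, this would contradict a Borsuk--Ulam theorem. It is only continuous in measure, and we use the group action to correct the errors on the level of chains.

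The use of a deformation together with spectral gap comes from Popa's cocycle superrigidity theorem for product groups \cite{Popa}. We need a counterpart in higher degrees, which we prove by the method of locally minimal cochains of Kaufman, Kazhdan and Lubotzky \cite{KKL} and Evra and Kaufman \cite{EK}. The closest argument is the one for finite cubical complexes due to Dinur, Lin and Vidick \cite{DLV}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects background. Sections \ref{sec:model}, \ref{sec:embedding} and \ref{sec:shears} carry out the three steps in the proof of Theorem \ref{thm:universal}. Section \ref{sec:cocycles} proves that small measurable cocycles on a product of trees are coboundaries, and Section \ref{sec:bernoulli} deduces Theorem \ref{thm:obstruction}. The proof of Theorem \ref{thm:obstruction} is independent of Sections \ref{sec:prelim}--\ref{sec:shears}. Section \ref{sec:questions} lists some open problems.

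\section{Preliminaries and notation}\label{sec:prelim}
In Sections \ref{sec:prelim}--\ref{sec:shears}, $G$ is a non-compact second countable Lie group, and actions on topological spaces are jointly continuous. The Euclidean norm is $|\cdot|$. An action on $\R^a$ extends to $S^a=\R^a\cup\{\infty\}$.

\subsection{Lengths and separated sets}
Fix a proper left invariant metric inducing the topology of $G$ \cite{Str}. Let $\|g\|$ be the distance from $g$ to the identity $e$, and let $B_r=\{g:\|g\|\le r\}$. These sets are compact and symmetric, and $B_rB_s\subset B_{r+s}$. On $G$ we use the right invariant metric $\dist(g,h)=\|hg^{-1}\|$. In a free Borel $G$-system we put $\dist(y,gy)=\|g\|$, and points in different orbits are at infinite distance.

A set is \emph{$r$-separated} if distinct points of it are at distance at least $r$. Let $n_r<\infty$ be the largest cardinality of a $1$-separated subset of $B_r$. If $L\subset G$ is Borel and the Borel set $Z$ meets each orbit in a countable set, then $LZ$ is Borel by the Lusin--Novikov theorem.

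\begin{lem}\label{lem:section}
Every free Borel $G$-system $Y$ contains a $1$-separated Borel set $\Sigma$ with $B_2\Sigma=Y$. For every $r\ge1$:
\begin{enumerate}[(i)]
\item $\Sigma$ is a union of $n_r$ Borel sets that are $r$-separated.
\item $\Sigma$ contains an $r$-separated Borel set $M$ with $B_{r+2}M=Y$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite{KST}, a locally finite Borel graph has a Borel proper coloring with countably many colors, and with $\Delta+1$ colors if its degrees are at most $\Delta$. Also, suppose that $Z$ is a countable union of $r$-separated Borel sets. Go through these sets in order, and keep the points at distance at least $r$ from all points kept earlier. This gives an $r$-separated Borel subset of $Z$ that comes within distance $r$ of every point of $Z$.

By Kechris \cite{Kec}, there is a Borel set $\Sigma_0$ that meets every orbit and is $\eta$-separated for some $\eta>0$. Let $(g_i)$ be dense in $G$. On each $g_i\Sigma_0$, the graph joining points at distance less than $1$ is locally finite. So the selection procedure applies to $\bigcup_i g_i\Sigma_0$ with $r=1$. This union is dense in every orbit, so the result $\Sigma$ satisfies $B_2\Sigma=Y$. Now (i) follows from the coloring theorem and (ii) from the selection procedure.
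\end{proof}

\begin{lem}\label{lem:measure}
Let $\mu$ be an invariant probability measure on a free Borel $G$-system $Y$, and let $M$ be a $1$-separated Borel set.
\begin{enumerate}[(i)]
\item For all $l,\epsilon>0$ there is $r=r(l,\epsilon)$ such that $\mu(B_lM)\le\epsilon$ whenever $M$ is $r$-separated.
\item For all $r,\eta>0$ there is $m=m(r,\eta)>0$ such that $\mu(B_\eta M)\ge m$ whenever $B_rM=Y$.
\end{enumerate}
The constants do not depend on $Y$, $\mu$ or $M$.
\end{lem}
\begin{proof}
Since $G$ is not compact, there are $q\ge1/\epsilon$ pairwise disjoint translates $g_iB_l$. If $r$ is more than twice the largest length of an element of their union, the sets $g_iB_lM$ are pairwise disjoint. This proves (i). For (ii), cover $B_r$ by finitely many left translates of $B_\eta$.
\end{proof}

\subsection{Admissible groups}
A smooth proper action preserves a Riemannian metric \cite{Pal}, and an isometry of a connected manifold is determined by its value and derivative at one point. So for a smooth, proper and effective action on $\R^n$,
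\begin{equation}\label{eq:frame}
gx=x\ \text{ and }\ D_xg=I\quad\Longrightarrow\quad g=e.
\end{equation}

\begin{lem}\label{lem:examples}
Infinite countable groups of finite virtual cohomological dimension, and non-compact closed subgroups of Lie groups with finitely many components, are admissible.
\end{lem}
\begin{proof}
A countable group $\Gamma_0$ of finite cohomological dimension acts smoothly, freely and properly on some $\R^n$ with $n\geq1$; see \cite{Joh}. Indeed, thicken a finite dimensional locally finite $K(\Gamma_0,1)$ to a smooth open manifold of dimension at least four. The product of its universal cover with $\R$ is a Euclidean space \cite{Sta}. If $\Gamma_0$ has finite index in $\Gamma$, let $\Gamma$ act by right translation on the space of $\Gamma_0$-equivariant maps $\Gamma\to\R^n$. This is a smooth, proper and effective action on $\R^{n[\Gamma:\Gamma_0]}$.

A Lie group $L$ with finitely many components has a compact subgroup $H$ with $L/H$ diffeomorphic to a Euclidean space \cite[Chapter XV]{Hoc}. Let $V\ne0$ be a faithful representation of $H$. The vector bundle $L\times_HV$ is diffeomorphic to a Euclidean space, and $L$ and its closed subgroups act on it smoothly, properly and effectively.
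\end{proof}

\subsection{Dimension theory}
We use the following facts about separable metrizable spaces \cite{Eng}. A countable union of closed sets of dimension at most $D$ has dimension at most $D$. A space of dimension $D$ embeds in $\R^{2D+1}$, and each of its open covers has an open refinement that is a union of $D+1$ families of pairwise disjoint sets. In particular, the base of a locally trivial principal bundle, if it has dimension $D$, is a union of $D+1$ open sets over each of which the bundle has a section.

\section{A finite dimensional compact model for free Borel systems}\label{sec:model}

\begin{prop}\label{prop:model}
There are a compact metrizable space $K$ with $\dim K\le\dim G$, a free action of $G$ on $K$, and compact sets $C_1,C_2,\ldots\subset K$ with these properties:
\begin{enumerate}[(i)]
\item If $i>2l$, then $(g,P)\mapsto gP$ is injective on $B_l\times C_i$.
\item $B_1C_i$ is a neighborhood of $C_i$ in $K$.
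\item Let $Y$ and $\Sigma$ be as in Lemma \ref{lem:section}, and for each $i$ let $M_i\subset\Sigma$ be an $i$-separated Borel set, possibly empty. Then there is an embedding $\kappa:Y\to K$ with $\kappa^{-1}(C_i)=M_i$ for all $i$.
\end{enumerate}
\end{prop}
\begin{proof}
Spaces of closed sets carry the Chabauty topology, which is compact and metrizable. Let $\mathcal D$ be the compact space of $1$-separated sets $D\subset G$ that meet every closed ball of radius $2$. Choose a continuous surjection $\pi$ from the Cantor set $\mathcal C$ onto $\{D\in\mathcal D:e\in D\}$, and put
\[
\mathbb A=\mathcal C\times\mathcal C\times\prod_{i\ge1}\{0,1,\dots,n_i\}.
\]
Let $K$ be the set of graphs $P\subset G\times\mathbb A$ of labellings $g\mapsto(p(g),q(g),c_1(g),c_2(g),\dots)$, defined on some $D\in\mathcal D$, that satisfy
\begin{equation}\label{eq:labels}
\pi(p(g))=Dg^{-1},\qquad c_i(g)\ne c_i(g')\ \text{ if }\ 0<\dist(g,g')<i\qquad(g,g'\in D).
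\end{equation}
These conditions are closed, so $K$ is compact. The group acts by $hP=\{(gh^{-1},a):(g,a)\in P\}$. If $hP=P$ and $g\in D$, then $g$ and $gh$ have the same label, so $h=e$ by \eqref{eq:labels}. Thus the action is free.

Let $K_0=\{P:e\in D\}$. On a connected subset of $K_0$ the continuous function $p(e)$ is constant. Hence $D=\pi(p(e))$ is constant there, and then so is the label of each $g\in D$. So the compact set $K_0$ is totally disconnected, and has dimension zero. The map $B_{1/3}\times K_0\to K$ is injective because the sets $D$ are $1$-separated. Finitely many translates of its image cover $B_2K_0=K$. This gives $\dim K\le\dim G$.

Put $C_i=\{P\in K_0:c_i(e)=0\}$. If $P$ and $hP$ lie in $C_i$, then $e$ and $h$ are points of $D$ with $c_i=0$, so $h=e$ or $\|h\|\ge i$. This proves (i). The set of $P$ for which some $g\in D$ has $\|g\|<1$ and $c_i(g)=0$ is open, and lies between $C_i$ and $B_1C_i$. This proves (ii).

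For (iii), put $D(y)=\{g:gy\in\Sigma\}$, so that $D(gy)=D(y)g^{-1}$. Label the points $y\in\Sigma$ as follows. Let $p(y)$ be the image of $D(y)$ under a Borel right inverse of $\pi$. Let $q$ be a Borel injection of $\Sigma$ into $\mathcal C$. Let $c_i$ be $0$ on $M_i$, and on $\Sigma\setminus M_i$ let it be a coloring by $1,\dots,n_i$ from Lemma \ref{lem:section}(i). Define $\kappa(y)$ by giving each $g\in D(y)$ the label of $gy$. This map is Borel and equivariant, and $\kappa^{-1}(C_i)=M_i$. It is injective because any $g\in D(y)$, together with $q(gy)$, determines $y$.
\end{proof}

\section{From proper actions to embeddings in a sphere}\label{sec:embedding}
The second step is the following auxiliary statement.

\begin{prop}\label{prop:embedding}
Let an admissible group $G$ act freely on a finite dimensional compact metrizable space $K$. Then $K$ embeds continuously and equivariantly in an action of $G$ on some $\R^a$. If $G$ is discrete and acts freely and properly on $\R^n$, and $\dim K=0$, then one can take $a=2n+3$.
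\end{prop}

Fix a smooth, proper and effective action on $\R^n$, or the given free action in the discrete case. Regard $K$ as a subset of some $\R^m$, with $m=1$ in the discrete case. An action on $\R^l\times\R^n$ is \emph{fibered} if the projection to $\R^n$ is equivariant. We let $G$ act diagonally on $K\times\R^n$.

\begin{lem}\label{lem:fibered}
For some $l$ there are a fibered action on $\R^l\times\R^n$ and a continuous map $\varphi:K\times\R^n\to\R^l$ such that $(k,x)\mapsto(\varphi(k,x),x)$ is injective and equivariant. In the discrete case of Proposition \ref{prop:embedding} one can take $l=n+1$.
\end{lem}
\begin{proof}
The action on $K\times\R^n$ is free and proper. By Palais's slice theorem \cite{Pal}, the quotient map to $Q=(K\times\R^n)/G$ is a locally trivial principal bundle. The space $Q$ is separable and metrizable, and it embeds locally in $K\times\R^n$, so $D=\dim Q$ is finite. Take open sets $Q_0,\dots,Q_D$ that cover $Q$ and admit sections, a partition of unity $(\phi_i)$ with $\supp\phi_i\subset Q_i$, and an embedding $\chi:Q\to\R^{2D+1}$. We view $\phi_i$ and $\chi$ as invariant functions on $K\times\R^n$.

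The section over $Q_i$ gives a continuous map $\gamma_i$ from the preimage of $Q_i$ to $G$, with $\gamma_i(gk,gx)=g\gamma_i(k,x)$. Let $J_i(k,x)$ be the derivative of $\gamma=\gamma_i(k,x)$ at the point $\gamma^{-1}x$. This is an invertible matrix, and $J_i(gk,gx)=D_xg\cdot J_i(k,x)$. Put
\[
\varphi=(\chi,\ \phi_0J_0,\ \dots,\ \phi_DJ_D),
\]
extending each product by zero. In the fiber over $x$, let $g$ act trivially on the first entry and by left multiplication by $D_xg$ on the others. Equivariance is then clear. If $\varphi(k,x)=\varphi(k',x)$, the first entry gives $(k',x)=g(k,x)$ for some $g$. An entry with $\phi_i\neq0$ gives $D_xg=I$. So $g=e$ by \eqref{eq:frame}.

In the discrete case, apply the same procedure to the covering $\R^n\to\R^n/G$. It gives $n+1$ invariant functions $\phi_i$ and equivariant maps $\gamma_i$ defined on open subsets of $\R^n$. Put $\varphi(k,x)=(\phi_i(x)\cdot\gamma_i(x)^{-1}k)_{i=0}^n\in\R^{n+1}$. This map is invariant and is injective in $k$, so we can let $G$ act trivially on $\R^{n+1}$.
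\end{proof}

\begin{lem}\label{lem:straight}
There is a fibered action on $\R^{m+l}\times\R^n$ with $g((k,0),x)=((gk,0),gx)$ for all $k\in K$.
\end{lem}
\begin{proof}
Since $K$ is compact, the map in Lemma \ref{lem:fibered} is a closed embedding. By Tietze's theorem there is a continuous $f:\R^l\times\R^n\to\R^m$ with $f(\varphi(k,x),x)=k$, and $\varphi$ extends to a continuous map $\bar\varphi:\R^m\times\R^n\to\R^l$. The map
\[
(w,u,x)\mapsto\big(w+f(u,x),\ u-\bar\varphi(w+f(u,x),x),\ x\big)
\]
is a composition of two shears, hence a homeomorphism. It sends $(0,\varphi(k,x),x)$ to $(k,0,x)$. Let $G$ act trivially on $w$ and as in Lemma \ref{lem:fibered} on $(u,x)$, and conjugate by this map.
\end{proof}

Proposition \ref{prop:embedding} follows from the next lemma, applied with $m+l$ in place of $m$. In the discrete case the resulting dimension is $1+(n+1)+n+1=2n+3$.

\begin{lem}\label{lem:collapse}
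Let $K\subset\R^m$ be a compact $G$-space. Suppose that $g(v,x)=(c(g,v,x),gx)$ is a fibered action on $\R^m\times\R^n$ with $c(g,k,x)=gk$ for $k\in K$. Then $G$ has an action on $\R^m\times\R^{n+1}$ with $g(k,0)=(gk,0)$ for $k\in K$.
\end{lem}
\begin{proof}
\emph{Step 1: A slowly varying radius.}
Choose $0=t_0<t_1<\cdots\to\infty$ such that $\|g\|\le i$ and $|x|\le t_i$ imply $|gx|\le t_{i+1}$. Let $\psi$ be the piecewise linear function with $\psi(t_i)=i$. For any $g$ and $x$, the least integer $i\ge\max\{\|g\|,\psi(|x|)\}$ satisfies $\psi(|gx|)\le i+1$. Hence $\psi(|gx|)\le\psi(|x|)+\|g\|+2$, and the same holds for $g^{-1}$. After the change of coordinates $x\mapsto\psi(|x|)x/|x|$ we may therefore assume that
\begin{equation}\label{eq:slow}
\big||gx|-|x|\big|\le\|g\|+2.
\end{equation}

\emph{Step 2: A slowly varying distance to $K$.}
By uniform continuity there is a sequence $\delta_i$, strictly decreasing to $0$, such that
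\begin{equation}\label{eq:delta}
\|g\|\le i,\quad |x|\le i^2,\quad k\in K,\quad |v-k|\le\delta_{i+1}\quad\Longrightarrow\quad|c(g,v,x)-gk|<\delta_i.
\end{equation}
Let $\delta(v)$ be the Euclidean distance from $v$ to $K$. Let $\lambda(v)$ be the piecewise linear function of $\delta(v)$ that equals $1/i$ at $\delta_i$, vanishes at $0$, and equals $1$ beyond $\delta_1$. We claim that if $g_j\to g$, $v_j\to k\in K$ and $\lambda(v_j)|x_j|$ is bounded, then $v'_j=c(g_j,v_j,x_j)$ satisfies
\begin{equation}\label{eq:claim}
v_j'\to gk\qquad\text{and}\qquad\lambda(v'_j)=(1+o(1))\lambda(v_j).
\end{equation}
This is clear along the indices with $v_j\in K$. For the others, define $i=i(j)\to\infty$ by $\delta_{i+2}<\delta(v_j)\le\delta_{i+1}$. Then $|x_j|=O(i)$, so for large $j$ both $|x_j|$ and $|g_jx_j|$ are at most $i^2$. Applying \eqref{eq:delta} with a point of $K$ nearest to $v_j$ gives $v'_j\to gk$ and $\delta(v'_j)<\delta_i$. If $\delta(v_j')\le\delta_{i+3}$, then \eqref{eq:delta} for $g_j^{-1}$ would give $\delta(v_j)<\delta_{i+2}$, which is false. So $\lambda(v_j)$ and $\lambda(v'_j)$ both lie between $1/(i+3)$ and $1/i$. This proves \eqref{eq:claim}.

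\emph{Step 3: The collapse.}
Write points of $\R^{n+1}$ as $y=(x,s)$, and let $G$ act on $\R^m\times\R^{n+1}$, trivially on $s$. Consider the closed sets
\[
W=K\times\{(x,s):s\ge0\},\qquad Z=K\times\{(0,s):s\ge0\}.
\]
The set $W$ is invariant. Use polar coordinates $y=r(\xi\sin\alpha,\cos\alpha)$ with $|\xi|=1$ and $0\le\alpha\le\pi$. Put $s^-=\max\{0,-s\}$, and define
\[
\Phi(v,y)=\big(v,R(\xi\sin\beta,\cos\beta)\big),\qquad R=\lambda(v)r+s^-,\qquad\beta=\lambda(v)\alpha+(1-\lambda(v))\max\{0,2\alpha-\pi\}.
\]
This map is continuous, because $\beta=\alpha$ when $\alpha\in\{0,\pi\}$, and $R\le2r$. For $v\notin K$ it is a bijection of the fiber over $v$. For $v\in K$ it maps $\{s<0\}$ bijectively onto the complement of the ray $\{(0,s):s\ge0\}$. By invariance of domain, $\Phi$ is a homeomorphism from the complement of $W$ onto the complement of $Z$.

Transport the action to the complement of $Z$ by $\Phi$, and let $G$ act on $Z$ by $g(k,y)=(gk,y)$. It remains to check continuity at points of $G\times Z$. Suppose that $g_j\to g$, that $p_j=(v_j,x_j,s_j)\notin W$, and that $\Phi(p_j)\to(k,0,t)\in Z$. We must show that $\Phi(g_jp_j)\to(gk,0,t)$. Write $\lambda_j=\lambda(v_j)$, and use primes for the coordinates of $g_jp_j$.

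Since $R_j=\lambda_jr_j+s_j^-\to t$, the sequence $\lambda_jr_j$ is bounded, so \eqref{eq:claim} applies. Also $\lambda_j\to0$, $s'_j=s_j$, and $r'_j=r_j+O(1)$ by \eqref{eq:slow}. Hence
\[
R'_j-R_j=\lambda'_j(r'_j-r_j)+(\lambda'_j-\lambda_j)r_j\to0.
\]
If $t=0$ we are done. If $t>0$, then $\beta_j\to0$, so $\limsup\alpha_j\le\pi/2$. This means that $s_j^-/r_j\to0$. Since $R_j=r_j(\lambda_j+s_j^-/r_j)$ tends to $t>0$, we get $r_j\to\infty$. Therefore $s_j^-/r'_j\to0$, and $\beta'_j\to0$ as required.
\end{proof}

\section{Full universality via almost equivariant shears}\label{sec:shears}
In this section $K$ and $C_i$ are those of Proposition \ref{prop:model}. We prove:

\begin{prop}\label{prop:full}
Let $a,b\ge1$. Suppose that $K$ embeds continuously and equivariantly in an action of $G$ on $S^a$, and that $G$ acts on $S^b$ with a dense set of points whose stabilizer is trivial. Then $G$ has a fully universal action on $S^{a+b+2}$.
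\end{prop}

\subsection{Conical actions and shears}
An action on a Euclidean space is \emph{conical} if $|gx|=|x|$ and $g(tx)=t\,gx$ for $t\ge0$. Every action on the unit sphere extends to a conical action. For a compactly supported homeomorphism $\Theta$ of a Euclidean $G$-space put
\[
\df_r(\Theta)=\sup\{|\Theta(gz)-g\Theta(z)|:\ g\in B_r,\ z\text{ arbitrary}\}.
\]
Such a homeomorphism is uniformly continuous. If $\omega$ is the modulus of continuity of $\Theta$, then
\begin{equation}\label{eq:compose}
\df_r(\Theta\circ\Theta')\le\df_r(\Theta)+\omega(\df_r(\Theta')).
\end{equation}

The first lemma gives isotopies whose speed is controlled uniformly over the whole group.

\begin{lem}\label{lem:isotopy}
Let $X$ be a conical $G$-space, $Q\subset X$ compact, $V\subset X$ non-empty and open, and $\epsilon>0$. There are a compactly supported isotopy $(T_t)_{0\le t\le1}$ of $X$ and $\eta>0$ such that $T_0=\id$, $T_1(Q)\subset V$, and
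\begin{equation}\label{eq:speed}
|gT_ty-gT_{t'}y|\le\epsilon\qquad\text{whenever } g\in G,\ y\in X,\ |t-t'|\le\eta.
\end{equation}
\end{lem}
\begin{proof}
Let $W$ be the open ball of radius $\epsilon/4$ about $0$. Choose a compactly supported isotopy of the form $P_t(y)=p_t(|y|)y/|y|$, starting at the identity, such that $P_1(Q)\subset W$ and $P_1(V)$ meets $W$. Choose an isotopy $J_t$, starting at the identity and compactly supported in $W$, with $J_1P_1(Q)\subset P_1(V)$. Let $T$ be the concatenation of $P_t$, $J_tP_1$ and $P_t^{-1}J_1P_1$.

In the first and last stages points move along rays, on which each $g$ is an isometry. So the displacement in \eqref{eq:speed} is uniformly small for small $\eta$. In the middle stage a point either stays fixed or remains in the invariant set $W$, whose diameter is $\epsilon/2$.
\end{proof}

\begin{lem}\label{lem:shear}
Let $X'$ and $X''$ be conical $G$-spaces, $Q\subset X''$ compact, $V\subset X''$ non-empty and open, and $r,\epsilon>0$. There is $R>0$ with the following property. Let $C\subset X'$ be a compact set such that the action map $B_R\times C\to X'$ is injective, and let $O\supset C$ be open. Then $X'\times X''$ has a compactly supported homeomorphism $\Theta(x,y)=(x,\Psi_xy)$ such that
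\[
\df_r(\Theta)\le2\epsilon,\qquad\Psi_x(Q)\subset V\ \text{ for }x\in C,\qquad\Psi_x=\id\ \text{ for }x\notin B_RO.
\]
\end{lem}
\begin{proof}
Take $T_t$ and $\eta$ from Lemma \ref{lem:isotopy}, and put $L=r/\eta$ and $R=L+2r$. The formula $\gamma(gc)=g$ defines a continuous map $\gamma:B_RC\to G$. Since $G$ is a manifold, $\gamma$ extends continuously to an open neighborhood $N$ of $B_RC$. For $x\in N$ put
\[
\Psi_{x,t}=\gamma(x)\,T_t\,\gamma(x)^{-1}.
\]
These homeomorphisms are all supported in one ball. If $x\in B_{L+r}C$ and $s\in B_r$, then $\gamma(sx)=s\gamma(x)$, and so $\Psi_{sx,t}(sy)=s\Psi_{x,t}(y)$. By compactness, $B_{L+r}C$ has an open neighborhood $N'$ such that $B_rN'\subset N$ and
\begin{equation}\label{eq:approx}
|\Psi_{sx,t}(sy)-s\Psi_{x,t}(y)|\le\epsilon\qquad(x\in N',\ s\in B_r,\ t\in[0,1],\ y\in X'').
\end{equation}
Choose a continuous $f:X'\to[0,1]$ that equals $1$ on $C$, has compact support in $O$, and satisfies $B_{L+r}\supp f\subset N'$. Put
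\[
\tau(x)=\max_{g\in G}\big(f(g^{-1}x)-\|g\|/L\big).
\]
Only $g\in B_L$ matter in this maximum. So $\tau$ is continuous, takes values in $[0,1]$, equals $1$ on $C$, and vanishes outside $B_L\supp f$. Moreover $|\tau(sx)-\tau(x)|\le\|s\|/L\le\eta$ for $s\in B_r$.

Define $\Psi_x=\Psi_{x,\tau(x)}$ for $x\in N$, and $\Psi_x=\id$ elsewhere. Then $\Theta$ is a compactly supported homeomorphism with the last two required properties. Let $s\in B_r$. If $\tau(x)=\tau(sx)=0$, then $\Psi_{sx}(sy)=s\Psi_x(y)$. Otherwise $x\in N'$, and
\[
|\Psi_{sx}(sy)-s\Psi_x(y)|\le|\Psi_{sx,\tau(sx)}(sy)-s\Psi_{x,\tau(sx)}(y)|+|s\Psi_{x,\tau(sx)}(y)-s\Psi_{x,\tau(x)}(y)|.
\]
The first term is at most $\epsilon$ by \eqref{eq:approx}. The second is at most $\epsilon$ by \eqref{eq:speed}, applied to the group element $s\gamma(x)$.
\end{proof}

Let $X_1=\R^{a+1}$ and $X_2=\R^{b+1}$ be the conical extensions of the two actions in Proposition \ref{prop:full}. Let $X=X_1\times X_2$, and identify $K\subset X_1$ with $K\times\{0\}\subset X$.

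\begin{lem}\label{lem:step}
For every non-empty open $U\subset X$ and all $r,\epsilon>0$ there is $l>0$ such that, for every integer $i>2l$, some compactly supported homeomorphism $\Theta$ of $X$ satisfies
\[
\df_r(\Theta)\le\epsilon,\qquad\Theta(C_i)\subset U,\qquad\Theta=\id\ \text{ on }K\setminus B_lC_i.
\]
\end{lem}
\begin{proof}
Choose non-empty open sets with $U_1\times U_2\subset U$, and a point $u\in U_2\setminus\{0\}$ with trivial stabilizer. Apply Lemma \ref{lem:shear} with
\[
X'=X_2,\quad X''=X_1,\quad Q=K,\quad V=U_1,\quad C=\{u\},\quad O=X_2\setminus\{0\}.
\]
We get $\Theta'$ with $\df_r(\Theta')\le\epsilon/2$ that fixes $X_1\times\{0\}$ pointwise and maps $K\times\{u\}$ into $U$. By compactness, $\Theta'(K\times V')\subset U$ for some open neighborhood $V'$ of $u$.

Now apply Lemma \ref{lem:shear} with $X'=X_1$, $X''=X_2$, $Q=\{0\}$, $V=V'$, and with a tolerance so small that \eqref{eq:compose} gives $\df_r(\Theta'\circ\Theta'')\le\epsilon$ for any resulting shear $\Theta''$. Let $R$ be the resulting constant, and put $l=R+1$. For $i>2l$, Proposition \ref{prop:model} allows us to take $C=C_i$ and an open set $O\supset C_i$ with $O\cap K\subset B_1C_i$. Then $\Theta''$ maps $C_i$ into $K\times V'$. Since $K$ is invariant, $K\cap B_RO\subset B_lC_i$, so $\Theta''$ fixes $K\setminus B_lC_i$ pointwise. Take $\Theta=\Theta'\circ\Theta''$.
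\end{proof}

\subsection{Passing to the limit}
\begin{proof}[Proof of Proposition \ref{prop:full}]
Let $(U_j)_{j\ge1}$ be a base of non-empty open sets for $X$. We construct numbers $l_j$, integers $i_1<i_2<\cdots$ and homeomorphisms $H_j=\Theta_1\circ\cdots\circ\Theta_j$, starting with $H_0=\id$. Given $H_{j-1}$, choose $\epsilon_j$ so that $H_{j-1}$ maps $\epsilon_j$-close points to $2^{-j}$-close points. Take $l_j$, $i_j$ and $\Theta_j$ from Lemma \ref{lem:step}, with $U=H_{j-1}^{-1}(U_j)$, $r=j$ and $\epsilon=\epsilon_j$. Then $H_j(C_{i_j})\subset U_j$, so there is $\eta_j>0$ with
\begin{equation}\label{eq:hit}
H_j(B_{\eta_j}C_{i_j})\subset U_j.
\end{equation}

\emph{The action.} Put $\rho_j(g)=H_j\,g\,H_j^{-1}$. For $g\in B_j$ and $z=H_jw$,
\[
|\rho_j(g)z-\rho_{j-1}(g)z|=|H_{j-1}(\Theta_j(gw))-H_{j-1}(g\Theta_j(w))|\le2^{-j}.
\]
So $\rho_j$ converges uniformly on each $B_r\times X$. The limit $\rho$ is continuous, and the action identities pass to the limit. We extend $\rho$ to $X\cup\{\infty\}=S^{a+b+2}$, and show that it is fully universal.

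Let $K_\infty$ be the set of $P\in K$ such that, for every $r$, we have $P\in B_{r+l_j}C_{i_j}$ for only finitely many $j$. This is an invariant Borel set. For $P\in K_\infty$ the sequence $H_j(P)$ is eventually constant; call its final value $H(P)$. The map $H$ is Borel, and it is injective because each $H_j$ is. Since $\rho_j(g)H_j(P)=H_j(gP)$, we have $\rho(g)H(P)=H(gP)$.

\emph{The embedding.} Let $Y$ be a free Borel $G$-system, with $\Sigma$ as in Lemma \ref{lem:section}. Using Lemmas \ref{lem:section}(ii) and \ref{lem:measure}, choose inductively $i_j$-separated Borel sets $M_j\subset\Sigma$ and numbers $m_j>0$ such that every invariant probability measure $\mu$ satisfies
\begin{equation}\label{eq:markers}
\mu(B_{j+l_j}M_j)\le2^{-j}\min\{1,m_1,\dots,m_{j-1}\},\qquad\mu(B_{\eta_j}M_j)\ge m_j.
\end{equation}
Let $Y_0$ be the set of $y$ such that, for every $r$, we have $y\in B_{r+l_j}M_j$ for only finitely many $j$. It is invariant and Borel, and by the Borel--Cantelli lemma it has full measure for every invariant $\mu$.

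Proposition \ref{prop:model}(iii) gives an embedding $\kappa:Y\to K$ with $\kappa^{-1}(C_{i_j})=M_j\cap Y_0$ for all $j$. Then $\kappa(Y_0)\subset K_\infty$. Also $\kappa(Y\setminus Y_0)\subset K_\infty$, since the orbits of these points avoid all the sets $C_{i_j}$. Hence $H\circ\kappa$ is an embedding of all of $Y$ into the action $\rho$.

Finally, fix $\mu$ and $j$. By \eqref{eq:markers}, the set
\[
(Y_0\cap B_{\eta_j}M_j)\setminus\bigcup_{t>j}B_{l_t}M_t
\]
has measure at least $m_j(1-2^{-j})>0$. For $y$ in this set, $\kappa(y)$ is fixed by every $\Theta_t$ with $t>j$. So $H(\kappa(y))=H_j(\kappa(y))\in U_j$ by \eqref{eq:hit}. Thus the image of $\mu$ has full support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Proposition \ref{prop:embedding} places $K$ in an action on some $S^a$. Let $G$ act on pairs $(J,x)$, where $J$ is an $n\times n$ matrix and $x\in\R^n$, by $g(J,x)=(D_xg\cdot J,gx)$. By \eqref{eq:frame}, the stabilizer is trivial whenever $J$ is invertible. Adding coordinates on which $G$ acts trivially, we obtain the second hypothesis of Proposition \ref{prop:full} for every $b\ge n^2+n$. If $G$ is discrete and acts freely and properly on $\R^n$, then $\dim K=0$, and we can take $a=2n+3$ and any $b\ge n$.
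\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:volume}]
Restrict the given action to its free part, which is an invariant Borel set of full measure, and embed it in the fully universal action. The image measure has full support. It has no atoms, since an atom would have an infinite orbit. By the Oxtoby--Ulam theorem \cite{OU}, a homeomorphism of $S^d$ carries any such probability measure to the normalized volume. Conjugate the action by this homeomorphism.

If $G$ is free, then $K$ is an invariant subset of a Cantor set with a $G$-action, for instance of $K\times\mathcal C$. Every homeomorphism of a Cantor set in $S^2$ extends to $S^2$ \cite[Chapter 13]{Moi}. Extending the free generators, we can take $a=2$. An embedding of $G$ in $\mathrm{PSL}_2(\R)$ gives $b=1$.
\end{proof}

\section{Small cocycles on products of trees}\label{sec:cocycles}
We now turn to Theorem \ref{thm:obstruction}. All chains and cochains are taken modulo $2$.

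\subsection{Measurable cochains}
Let $T_1,\dots,T_k$ be regular trees of finite degrees $r_i\ge3$, and let $E=T_1\times\cdots\times T_k$, viewed as a cubical complex. For $J\subset\{1,\dots,k\}$, let $E_J$ be the set of cells whose $i$-th coordinate is an edge for $i\in J$ and a vertex for $i\notin J$. A \emph{facet} of a cell is a face of codimension one.

Let a group $\Lambda$ act on each tree, preserving its bipartition. Assume that the action on the vertices of $E$ is free and has finitely many orbits. Then no cell contains two vertices of the same orbit, and $\Lambda$ acts freely on cells. Let $\Lambda$ also act on a standard probability space $(\Omega,\nu)$, preserving $\nu$. We ignore null sets.

Means and $L^2$ norms of $\Lambda$-invariant functions on $E_J\times\Omega$ are computed by averaging over the finite set $\Lambda\backslash E_J$ and integrating over $\Omega$. For $J\subset I$, the orbits of incident pairs $(\sigma,\tau)\in E_J\times E_I$ project constant-to-one onto both $\Lambda\backslash E_J$ and $\Lambda\backslash E_I$. So averaging over incident cells preserves means and does not increase $L^2$ norms. For $i\notin J$ and $\sigma\in E_J$, let $A_iu(\sigma,\omega)$ be the average of $u(\sigma',\omega)$ over the $r_i$ cells $\sigma'$ obtained by moving the $i$-th coordinate of $\sigma$ to an adjacent vertex.

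\begin{defn}
The action on $\Omega$ is \emph{$\lambda$-expanding} if $\|A_iu\|_2\le\lambda\|u\|_2$ for all $J$, all $i\notin J$, and all invariant square integrable functions $u$ on $E_J\times\Omega$ such that $\int u(\sigma,\omega)\,d\nu(\omega)=0$ for every $\sigma$.
\end{defn}

Let $V$ be a vector space over $\Z/2$, of any cardinality, with a linear action of $\Lambda$. Let $C^q(V)$ be the space of functions $f(\tau,\omega)\in V$ of a $q$-cell $\tau$ and a point $\omega\in\Omega$ such that each $f(\tau,\cdot)$ is measurable and takes countably many values, and
\[
f(g\tau,g\omega)=gf(\tau,\omega)\qquad(g\in\Lambda).
\]
Put $C^{-1}(V)=0$. The coboundary $\delta f(\tau,\omega)$ is the sum of $f(\cdot,\omega)$ over the facets of $\tau$. Let $\|f\|$ be the sum, over $|I|=q$, of the mean of the indicator of $\{f\ne0\}$ on $E_I\times\Omega$. This function is subadditive.

\begin{prop}\label{prop:small}
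Put $\lambda_k=k^{-2}2^{-3k-1}$, and suppose that the action on $\Omega$ is $\lambda_k$-expanding. There are $\epsilon_0>0$ and $L_0$ such that the following holds for every $V$ and every $0\le q<k$. If $f\in C^q(V)$, $\delta f=0$ and $\|f\|<\epsilon_0$, then $f=\delta b$ for some $b\in C^{q-1}(V)$ with $\|b\|\le L_0\|f\|$.
\end{prop}

\subsection{Local minimality}
Let $\sigma\in E_J$, and let $f$ be a $V$-valued function on the $q$-cells containing $\sigma$. Define
\[
|f|_\sigma=\sum_{I\supset J,\ |I|=q}\frac{\#\{\tau\in E_I:\tau\supset\sigma,\ f(\tau)\ne0\}}{\#\{\tau\in E_I:\tau\supset\sigma\}}.
\]
For a $(q+1)$-cell $\tau\supset\sigma$, let $\delta_\sigma f(\tau)$ be the sum of $f$ over those facets of $\tau$ that contain $\sigma$. If $f$ is extended by zero to the other cells, then $\delta f$ is the extension of $\delta_\sigma f$ by zero. The next lemma is an instance of Gromov's method of random cones \cite{Gro}. Its constant does not depend on the degrees.

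\begin{lem}\label{lem:cone}
Let $\dim\sigma\le q<k$. For every $f$ as above there is a function $b$ on the $(q-1)$-cells containing $\sigma$ such that $|f+\delta_\sigma b|_\sigma\le k4^k|\delta_\sigma f|_\sigma$.
\end{lem}
\begin{proof}
A cell containing $\sigma$ is specified by choosing, for each $i\notin J$, either nothing or one of the $r_i$ edges at the $i$-th coordinate of $\sigma$. So the complex with differential $\delta_\sigma$ is the tensor product of $V$ and the complexes $\delta_i:\Z/2\to(\Z/2)^{r_i}$ for $i\notin J$, where $\delta_i$ is the inclusion of the constants.

Choose one such edge $t_i$ for each $i\notin J$, uniformly and independently. Let $h_i:(\Z/2)^{r_i}\to\Z/2$ be evaluation at $t_i$, and put $\pi_i=1+\delta_ih_i+h_i\delta_i$. The chain map $\pi_i$ vanishes in degree zero, and in degree one it is $\pi_i\phi(t)=\phi(t)+\phi(t_i)$. With all indices outside $J$, put $h=\sum_i(\prod_{j<i}\pi_j)h_i$. A telescoping sum gives
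\[
\delta_\sigma h+h\delta_\sigma=1+\prod_i\pi_i.
\]
The last product vanishes on functions of $q$-cells, since a $q$-cell omits some direction. Thus $f+\delta_\sigma hf=h\delta_\sigma f$.

The value of $h\delta_\sigma f$ at $\tau$ is a sum of at most $k2^k$ values $\delta_\sigma f(\tau')$. Each $\tau'$ is obtained from $\tau$ by adding an edge $t_i$ and replacing some other edges by the corresponding $t_j$. If $\tau$ is uniform among the cells of $E_I$ containing $\sigma$, then $\tau'$ is uniform among the cells of some $E_{I'}$ containing $\sigma$. Summing over the at most $2^k$ sets $I$, we see that the expectation of $|h\delta_\sigma f|_\sigma$ is at most $k4^k|\delta_\sigma f|_\sigma$. Take $b=hf$ for a suitable choice of the $t_i$.
\end{proof}

Call $f\in C^q(V)$ \emph{locally minimal} if, for almost every $\omega$ and every vertex $v$, the number $|f(\cdot,\omega)|_v$ cannot be decreased by adding some $\delta_vb$. The same then holds with $v$ replaced by any cell $\sigma$. Indeed, if $v$ is a vertex of $\sigma\in E_J$, then a change supported on the cells containing $\sigma$ alters $|f|_\sigma$ by $\prod_{i\in J}r_i$ times the amount by which it alters $|f|_v$.

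\begin{lem}\label{lem:minimize}
There is $L_0$, depending only on the action on $E$, such that for every $f\in C^q(V)$ there is $b\in C^{q-1}(V)$ with $f+\delta b$ locally minimal, $\|f+\delta b\|\le\|f\|$ and $\|b\|\le L_0\|f\|$.
\end{lem}
\begin{proof}
Run cyclically, forever, through a set of representatives $v$ of the vertex orbits. At the step for $v$, choose for each $\omega$ a function $b_\omega$ on the $(q-1)$-cells containing $v$ that decreases $|f(\cdot,\omega)|_v$, if there is one, and put $b_\omega=0$ otherwise. Make the choice depend only on the values of $f(\cdot,\omega)$ on the cells containing $v$. There are countably many possibilities for these, so the choice is measurable and countably valued. No cell contains two translates of $v$, so $b_\omega$ extends equivariantly to an element $b'\in C^{q-1}(V)$ supported on the cells that contain a translate of $v$. Replace $f$ by $f+\delta b'$.

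There are $(|\Lambda\backslash E_\emptyset|/2^q)\prod_{i\in I}r_i$ orbits in $E_I$ when $|I|=q$. So the change in $\|f\|$ is a fixed positive multiple of the integral of the change in $|f(\cdot,\omega)|_v$. A non-zero change in $|f|_v$ is at least $1/\prod_ir_i$ in size. Hence, with $\theta=\nu\{\omega:b_\omega\ne0\}$, the step decreases $\|f\|$ by at least $c\theta$, while $\|b'\|\le c'\theta$. Here $c,c'>0$ depend only on the action on $E$.

The sum of the numbers $\theta$ over all steps is at most $1/c$ times the original $\|f\|$. By the Borel--Cantelli lemma, almost surely each cell is affected by only finitely many steps. The sum $b$ of all the cochains $b'$ is therefore defined, and it has the required properties with $L_0=c'/c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
By Lemma \ref{lem:minimize} it suffices to show that a locally minimal cocycle $f$ vanishes if $p=\|f\|$ is small enough. For cells $\sigma$ of dimension at most $q$, put $u(\sigma,\omega)=|f(\cdot,\omega)|_\sigma$. This is an invariant function whose mean on each $E_J\times\Omega$ is at most $p$. Fix $\sigma\in E_J$, and suppress $\omega$. Local minimality and Lemma \ref{lem:cone} give
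\[
u(\sigma)\le k4^k|\delta_\sigma f|_\sigma.
\]

Let $I\supset J$ have $q+1$ elements, and let $\tau$ be uniform among the cells of $E_I$ containing $\sigma$. Since $\delta f=0$, if $\delta_\sigma f(\tau)\ne0$ then $f$ is non-zero on a facet of $\tau$ that does not contain $\sigma$. There are two kinds of such facets.
\begin{itemize}
\item For each $i\in I\setminus J$ there is one in $E_{I\setminus\{i\}}$. It contains a uniformly distributed neighbor $\sigma'$ of $\sigma$ in direction $i$, and it is uniform among the cells of $E_{I\setminus\{i\}}$ containing $\sigma'$. So $f$ is non-zero on it with probability at most $A_iu(\sigma)$.
\item For each $i\in J$ there are two in $E_{I\setminus\{i\}}$. Each contains a fixed facet $\sigma''$ of $\sigma$, and is uniform among the cells of $E_{I\setminus\{i\}}$ containing $\sigma''$. So $f$ is non-zero on it with probability at most $u(\sigma'')$.
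\end{itemize}
Summing over $I$ gives
\begin{equation}\label{eq:local}
u(\sigma)\le k8^k\Big(\sum_{i\notin J}A_iu(\sigma)+\sum_{\sigma''\text{ facet of }\sigma}u(\sigma'')\Big).
\end{equation}

Let $N_j$ be the maximum, over $|J|=j$, of the $L^2$ norm of $u$ on $E_J\times\Omega$, and put $N_{-1}=0$. Let $m$ be the number of orbits of cells. The function $\bar u(\sigma)=\int u(\sigma,\omega)\,d\nu$ is at most $mp$. Applying the expansion hypothesis to $u-\bar u$, we get $\|A_iu\|_2\le\lambda_kN_j+mp$ on $E_J\times\Omega$. So \eqref{eq:local} yields
\[
N_j\le k^28^k\big(\lambda_kN_j+mp+2N_{j-1}\big).
\]
Since $k^28^k\lambda_k=1/2$, induction on $j$ gives $N_q\le Cp$, where $C$ depends only on $k$ and $m$. On $q$-cells, $u$ is the indicator of $\{f\ne0\}$, so $N_q^2\ge2^{-k}p$. Thus $p=0$ or $p\ge2^{-k}C^{-2}$.
\end{proof}

\section{Bernoulli shifts with no model on a manifold}\label{sec:bernoulli}
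A Bernoulli shift of $\Gamma$ is the shift action on $(A^\Gamma,\kappa^\Gamma)$, where $(A,\kappa)$ is a standard probability space. Put $r(k)=4\lambda_k^{-2}$.

\subsection{Expansion}
\begin{lem}\label{lem:expanding}
Let $\Gamma$ satisfy (a) or (b) of Theorem \ref{thm:obstruction}. There are a group $\Lambda$ acting on a product $E$ of $k$ trees as in Section \ref{sec:cocycles}, and a homomorphism $\Lambda\to\Gamma$ with infinite image, such that every Bernoulli shift of $\Gamma$ is $\lambda_k$-expanding as a $\Lambda$-action.
\end{lem}
\begin{proof}
The representation $\pi$ of $\Gamma$ on the functions of mean zero on a Bernoulli shift is contained in a multiple of the regular representation \cite[Section 2.3]{KL}. The same holds for its restriction to any subgroup. The functions $u$ in the definition of expansion are the equivariant maps from $E_J$ to the space of $\pi$.

In case (b), let $\Lambda$ be the finite index subgroup of the given group that preserves all the bipartitions. The equivariant maps $E_J\to\ell^2(\Lambda)$ are identified with $\ell^2(E_J)$ by evaluation at $e$. There $A_i$ is a direct sum of copies of the simple random walk operator on $T_i$. By Kesten \cite{Kes1}, its norm is $2\sqrt{r_i-1}/r_i\le\lambda_k$.

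In case (a), let $\Gamma_1,\dots,\Gamma_k$ be the commuting subgroups. By Kesten's criterion \cite{Kes2}, $\Gamma_i$ has a finite symmetric subset containing $e$ whose averaging operator on $\ell^2(\Gamma_i)$ has norm less than $1$. Passing to a high power, we get a list $a_1=e,a_2,\dots,a_r$ in $\Gamma_i$, possibly with repetitions, such that $\|\frac1r\sum_s\pi(a_s)\|\le\lambda_k$. Let $\Lambda_i$ be free on $b_2,\dots,b_r$, put $b_1=e$, and map $b_s$ to $a_s$. Let $T_i$ be the $r$-regular tree with vertex set $\Lambda_i\times\{0,1\}$ in which $(g,0)$ is joined to each $(gb_s,1)$. Take $\Lambda=\prod_i\Lambda_i$. On orbit representatives, $A_i$ exchanges the two kinds of vertices of $T_i$ and acts by $\frac1r\sum_s\pi(a_s)$ or by its adjoint. So its norm is at most $\lambda_k$.
\end{proof}

\subsection{A Borsuk--Ulam lemma for chains}
For a manifold $M$ without boundary, let $M^*=\{(x,x')\in M\times M:x\ne x'\}$, and let $\iota$ be the involution that exchanges the coordinates. Let $S_*$ be the singular chain complex of $M^*$ modulo $2$. The \emph{augmentation} of a $0$-chain is the sum of its coefficients. The following argument is classical.

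\begin{lem}\label{lem:BU}
If $H_{n+1}(M^*/\iota;\Z/2)=0$, there are no chains $u_j\in S_j$, $0\le j\le n+1$, such that $u_0$ has augmentation $1$ and $\partial u_j=(1+\iota)u_{j-1}$ for $j\geq1$.
\end{lem}
\begin{proof}
The involution is free. So the kernel of $1+\iota$ on $S_*$ equals its image, and $S_*/(1+\iota)S_*$ is the singular complex of $M^*/\iota$. The image of $u_{n+1}$ in this quotient is a cycle, so $u_{n+1}=\partial v_{n+2}+(1+\iota)v_{n+1}$ for some chains $v_{n+2},v_{n+1}$. Taking boundaries gives $(1+\iota)(u_n+\partial v_{n+1})=0$, so $u_n=\partial v_{n+1}+(1+\iota)v_n$ for some $v_n$. Continuing downwards, we reach $u_0=\partial v_1+(1+\iota)v_0$, which has augmentation $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:obstruction}}
Suppose that $(Y,\mu)$ is a Bernoulli shift of $\Gamma$ and that $\phi:Y\to M$ is equivariant and not almost everywhere constant. Since $Y\times Y$ is ergodic, $\phi(y)\ne\phi(y')$ for almost every pair. In particular $d\ge1$. If $M$ has boundary we replace it by its double. Thus
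\[
\Phi(y,y')=(\phi(y),\phi(y'))
\]
maps an invariant conull subset of $Y\times Y$ into $M^*$. It commutes with $\Gamma$ and with the exchange of coordinates, which we call $\iota$ on both spaces.

Put $n=2d$ in general, and $n=d$ if $M=S^d$. Then $n<k$, and $H_{n+1}(M^*/\iota;\Z/2)=0$. Indeed $M^*/\iota$ is a manifold of dimension $2d$, and for the sphere it deformation retracts onto the space $\R P^d$ of antipodal pairs. We shall construct the chains excluded by Lemma \ref{lem:BU}. Take $\Lambda$ and $E$ from Lemma \ref{lem:expanding}.

\medskip
\emph{Step 1: A countably valued replacement for $\Phi$.}
We construct cochains $z^p\in C^p(S_p)$ over $Y\times Y$, for $0\le p\le k$, such that $z^0$ takes values in single points, and
\begin{equation}\label{eq:zigzag}
\partial z^{p+1}=\delta z^p,\qquad z^p(\tau,\iota w)=\iota z^p(\tau,w).
\end{equation}
Choose a countable base $\mathcal B$ of $M^*$ that consists of contractible open sets and is invariant under $\Lambda\times\langle\iota\rangle$. This group acts freely on the pairs $(\tau,w)$, where $\tau$ is a cell and $w\in Y\times Y$ is off the diagonal. A Borel fundamental domain is given by a set of representatives of the cells and by the points $w=(y,y')$ with $y<y'$, for a Borel linear order on $Y$. We make all choices on this domain and extend them equivariantly.

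By downward induction on $\dim\tau$, let $U(\tau,w)$ be the first member of $\mathcal B$ that contains $\Phi(w)$ and lies in $U(\tau',w)$ for each of the finitely many cells $\tau'\supsetneq\tau$. For a vertex $v$, let $z^0(v,w)$ be a point of $U(v,w)$. Suppose that $z^p(\sigma,w)$ has been defined, with support in $U(\sigma,w)$, for all $p$-cells $\sigma$. For a $(p+1)$-cell $\tau$, the chain $\delta z^p(\tau,w)$ is a reduced cycle in the contractible set $U(\tau,w)$. Let $z^{p+1}(\tau,w)$ be a chain in this set that has it as boundary. We let each choice depend only on the set and the cycle, which take countably many values. So the $z^p$ are measurable and countably valued.

\medskip
\emph{Step 2: An antipodal family.}
Let $\Omega=Y\times Y\times(S^{n+1})^\Gamma$, with the uniform measure on each sphere. This is again a Bernoulli shift. For $\theta\in S^{n+1}$, define $\alpha_\theta:\Omega\to Y\times Y$ by sending $(y,y',\xi)$ to the pair obtained from $(y,y')$ by exchanging $y_g$ and $y'_g$ at exactly those $g\in\Gamma$ with $\langle\xi_g,\theta\rangle<0$. Each $\alpha_\theta$ is equivariant and measure preserving, and $\alpha_{-\theta}=\iota\circ\alpha_\theta$ almost everywhere.

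For every countably valued measurable function $F$ on $Y\times Y$,
\begin{equation}\label{eq:continuity}
\nu\{F\circ\alpha_\theta\ne F\circ\alpha_{\theta'}\}\to0\quad\text{uniformly as }|\theta-\theta'|\to0.
\end{equation}
This is clear if $F$ depends on finitely many sites. The general case follows by approximation in measure, since the maps $\alpha_\theta$ preserve measure.

From now on cochains are taken over $\Omega$. Truncate the singular complex by putting $V_q=S_q$ for $0\le q<n$, $V_n=S_n/\partial S_{n+1}$, and $V_q=0$ for all other $q$. Define
\[
\Tot_m=\bigoplus_{p\ge0}C^p(V_{p+m}),\qquad\mathbf d=\delta+\partial:\Tot_m\to\Tot_{m-1},
\]
and let the norm of an element be the sum of the norms of its components. The involution $\iota$ acts on $\Tot_*$ through the coefficients. It commutes with $\mathbf d$ and preserves norms.

Let $z_\theta\in\Tot_0$ have the components $z^p(\tau,\alpha_\theta\omega)$, taken in $V_p$. By \eqref{eq:zigzag} and \eqref{eq:continuity},
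\begin{equation}\label{eq:family}
\mathbf dz_\theta=0,\qquad z_{-\theta}=\iota z_\theta,\qquad\|z_\theta+z_{\theta'}\|\to0\ \text{ uniformly as }|\theta-\theta'|\to0.
\end{equation}

\medskip
\emph{Step 3: Small cycles bound small chains.}
We claim that there are $\epsilon_1>0$ and $L_1$ such that, for $m\ge0$, every $x\in\Tot_m$ with $\mathbf dx=0$ and $\|x\|<\epsilon_1$ equals $\mathbf dx'$ for some $x'$ with $\|x'\|\le L_1\|x\|$.

Let $x^p$ be the non-zero component with the largest $p$. Then $p\le n<k$, and $\mathbf dx=0$ implies $\delta x^p=0$. By Lemma \ref{lem:expanding} and Proposition \ref{prop:small}, we have $x^p=\delta b$ with $b\in C^{p-1}(V_{p+m})\subset\Tot_{m+1}$ and $\|b\|\le L_0\|x\|$. The cycle $x+\mathbf db$ has no components of index $p$ or higher, and its norm is at most $(1+L_0)\|x\|$. After at most $n+1$ such steps we reach zero. This proves the claim, with $\epsilon_1=\epsilon_0(1+L_0)^{-n}$.

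\medskip
\emph{Step 4: The contradiction.}
Fix a small $\epsilon>0$. By \eqref{eq:family}, there is a triangulation of $S^{n+1}$, invariant under the antipodal map, with $\|z_\theta+z_{\theta'}\|<\epsilon$ for adjacent vertices. We define a chain map $\Psi$ from its simplicial chains to $\Tot_*$. Put $\Psi(\theta)=z_\theta$ on vertices. For $m=1,\dots,n+1$ in turn, pick one simplex $\Delta$ from each antipodal pair of $m$-simplices. Use Step 3 to choose $\Psi(\Delta)\in\Tot_m$ with $\mathbf d\Psi(\Delta)=\Psi(\partial\Delta)$, and put $\Psi(-\Delta)=\iota\Psi(\Delta)$.

The cycle $\Psi(\partial\Delta)$ has norm less than $\epsilon$ when $m=1$. From one dimension to the next, the bound on its norm is multiplied by at most $(n+2)L_1$. These bounds do not depend on the triangulation, so Step 3 applies throughout if $\epsilon$ is small enough.

Now fix a vertex $v$ of $E$ and a point $\omega\in\Omega$ outside the finitely many null sets where the above identities fail. Evaluating the component of index $p=0$ at $(v,\omega)$ turns $\Psi$ into a chain map $\psi$ from the simplicial chains of $S^{n+1}$ to $V_*$. It intertwines the antipodal map with $\iota$, and it sends vertices to points.

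The reduced homology of $S^{n+1}$ vanishes in degrees at most $n$. So there are simplicial chains $x_0,\dots,x_{n+1}$ such that $x_0$ is a vertex and $\partial x_j$ is the sum of $x_{j-1}$ and its antipode. For $j\le n$, let $u_j\in S_j$ represent $\psi(x_j)$. Then $\partial u_j=(1+\iota)u_{j-1}$ for $1\le j\le n$. Since $V_{n+1}=0$, the chain $(1+\iota)u_n$ vanishes in $V_n=S_n/\partial S_{n+1}$, so it equals $\partial u_{n+1}$ for some $u_{n+1}\in S_{n+1}$. This contradicts Lemma \ref{lem:BU}. \qed

\subsection{Examples}
\begin{proof}[Proof of Corollary \ref{cor:products}]
The group $F_2^k$ acts smoothly, freely and properly on a product of $k$ hyperbolic planes, so Corollary \ref{cor:volume} applies with $n=2k$. It also satisfies condition (a) of Theorem \ref{thm:obstruction}. The group $F_2\wr\Z$ satisfies (a) for every $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rotations}]
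Let $S$ be a finite set of primes. Since $\SO_3(\R)$ is compact, $\SO_3(\Z[1/S])$ is a cocompact lattice in $\prod_{p\in S}\SO_3(\Q_p)$ \cite[Section I.3.2]{Mar}. The factor at $p=2$ is compact. For odd $p$ the factor is $\mathrm{PGL}_2(\Q_p)$, which acts properly and vertex transitively on the $(p+1)$-regular tree. The lattice is finitely generated and linear, so by Selberg's lemma it has a torsion-free subgroup of finite index. This subgroup acts freely and cocompactly on the product of the trees.

If only finitely many primes are invertible in $R$, then $\SO_3(R)$ is therefore infinite and of finite virtual cohomological dimension, and Corollary \ref{cor:volume} applies. Otherwise, for any $k$, let $S$ consist of $k$ invertible primes larger than $r(k)$. This verifies condition (b) of Theorem \ref{thm:obstruction} for every $k$.
\end{proof}

\section{Further questions and remarks}\label{sec:questions}
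\begin{enumerate}
\item The hypotheses: Freeness cannot be dropped from Corollary \ref{cor:volume}. A free group of infinite rank acts on the Bernoulli shift of its quotient $(\Z/2)^\infty$, and a fully supported model on a sphere would contradict \cite{MS}. Nor can the homeomorphisms be made Lipschitz. In a non-trivial Bernoulli shift of $\Z^2$ or $F_2$, every element other than the identity has infinite entropy.

\item The least dimension: What is the least $d$ for which $F_2^k$ has a fully universal action on $S^d$? We only know it up to a constant factor. Our methods do not decide whether every free action of $F_2$ or of $\Z^2$ has a volume preserving model on a surface.

\item A characterization: Theorems \ref{thm:universal} and \ref{thm:obstruction} do not cover all countable groups. Which groups have a fully universal action on a compact manifold? Does a non-zero $\ell^2$-Betti number in degree $k$ force the dimension of a model of the Bernoulli shift to be at least a constant multiple of $k$?

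\item Other manifolds: Which closed manifolds can replace the sphere in Theorem \ref{thm:universal}? In particular, does every torsion-free admissible group have a fully universal action on a torus?
\end{enumerate}

\end{document}
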